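# The degree of singular Toda systems of every Lie type, and a Luo–Tian criterion for SU(3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Leray–Schauder degree of the Toda system of an arbitrary simple Lie algebra, with arbitrary singular sources, on any closed oriented surface. The generating series is a product of Weyl numerators. Complete formulas were previously known for $SU(2)$ and $SU(3)$. As a consequence, the existence theorem of Hyder, Lin and Wei extends to supercritical parameters in every rank. For their $SU(3)$ problem we also prove a necessary and sufficient condition for existence in an explicit range of weights.

## 1. Introduction

### 1.1 Known results

Let $(a_{ij})$ be the Cartan matrix of a simple Lie algebra of rank $n$. Given distinct points $P_1,\dots,P_m\in\mathbb C$ and numbers $\beta_{i\ell}<1$, consider

$$
-\Delta U_i=\sum_{j}a_{ij}e^{2U_j}+2\pi\sum_{\ell}\beta_{i\ell}\delta_{P_\ell}\ \text{ in }\mathbb C,\qquad U_i=-2\log|z|+O(1)\ \text{ at }\infty, \tag{P}
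$$

with $U_i+\beta_{i\ell}\log|z-P_\ell|$ continuous at $P_\ell$. The masses $\rho_j=\frac1{2\pi}\int e^{2U_j}$ are determined by $\sum_ja_{ij}\rho_j=2-\sum_\ell\beta_{i\ell}$.

For $n=1$, $m\ge3$ and $\beta_\ell\in(0,1)$, Luo and Tian [LT] proved that (P) is solvable if and only if $2\beta_k<\sum_\ell\beta_\ell<2$ for all $k$. For $SU(3)$ and $\beta_{i\ell}\in[0,1)$, Hyder, Lin and Wei [HLW] proved existence when $\sum_\ell\beta_{i\ell}<2$ and

$$0<\rho_i<1-\beta_{i\ell}\quad\text{for all }i,\ell. \tag{1.1}$$

Existence and non-existence results of this kind for other Lie algebras are in [HWY].

Problem (P) is a special case of a mean field system. Let $M$ be a closed connected oriented surface of area one, with Green function $G$. Let $S\subset M$ be finite, $\gamma_j(p)>-1$ for $p\in S$, and $h_j>0$ smooth. The system is

$$
-\Delta u_i=4\pi\sum_ja_{ij}\rho_j\Big(\frac{H_je^{u_j}}{\int_MH_je^{u_j}}-1\Big),\quad \int_Mu_i=0,\qquad H_j=h_je^{-4\pi\sum_{p}\gamma_j(p)G(\cdot,p)}. \tag{T}
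$$

The best previous results on (T) known to me are the following.

* For $n=1$, the degree was computed by Chen and Lin [CL].
* For $SU(3)$, variational existence results are in [BJMR, BM]. The full degree formula was recently proved by Lee, Li, Wei, Yang and Zhang [L1, L2]. Hu, Wang and Zhang [HWZ] treat $SU(3)$ on surfaces with boundary.
* For $B_2$ and $G_2$, the degree is known in restricted parameter ranges, by work of Lee–Lin–Wei–Yang, Lee–Lin–Yang–Zhang and Lee–Lin–Yan (see the introduction of [L1]).
* In higher rank there are a priori estimates for types $A_n,B_n,C_n$ [LYZ], and a classification of local masses for constant coefficients in all types [N]. I know of no general degree formula.

### 1.2 Notation

Let $\alpha_1,\dots,\alpha_n$ be simple roots spanning a Euclidean space $V$, with $a_{ij}=\langle\alpha_j,\alpha_i^\vee\rangle$ and $\alpha_i^\vee=2\alpha_i/|\alpha_i|^2$. Let $W$ be the Weyl group, $s_j$ the simple reflections, and $Q=\bigoplus\mathbb Z\alpha_j$.

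We use two kinds of coordinates.

* *Mass vectors* $\rho,\sigma,\tau$ are written $\sigma=\sum\sigma_j\alpha_j$. We put $\|\sigma\|=\sum|\sigma_j|$. The relations $\sigma\le\rho$ and $\sigma<\rho$ are meant in every coordinate, and $V_+=\{\sigma\ge0\}$.
* For *fields and weights* $u,v,\gamma,\theta$, a subscript means $u_j=\langle u,\alpha_j^\vee\rangle$.

Let $\varpi$ be the half-sum of the positive roots, so $\langle\varpi,\alpha_j^\vee\rangle=1$. Put $\gamma(p)=0$ for $p\notin S$, and $\theta(p)=\varpi+\gamma(p)$. For $\theta$ with all $\theta_j>0$ define

$$
N_\theta=\sum_{w\in W}\det(w)\,x^{\theta-w\theta},\qquad
\mathcal S(\theta)=\{\sigma\in V_+:\ |\theta-\sigma|=|\theta|,\ \ \theta-\sigma\in W\theta+Q\}.
$$

The set $\mathcal S(\theta)$ is finite and contains $\theta-W\theta$. We work with formal series $\sum c_\sigma x^\sigma$ whose support is a locally finite subset of $V_+$. Those with constant term $1$ are invertible.

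Let $\Sigma$ be the locally finite set of all finite sums $\sum_{p\in M}\sigma(p)$ with $\sigma(p)\in\mathcal S(\theta(p))$. Call $\rho>0$ **nonresonant** if every $\sigma\in\Sigma$ with $\sigma\le\rho$ satisfies $\sigma<\rho$. The resonant $\rho$ lie in a locally finite union of hyperplanes.

### 1.3 New results

**Theorem 1.** *For every simple Lie algebra and every nonresonant $\rho$, the solution set of (T) is compact in $C(M;V)$. The Leray–Schauder degree $d(\rho)$ is the sum of the coefficients of the monomials $x^\sigma$ with $\sigma<\rho$ in*

$$N_\varpi^{\,\chi(M)-|S|}\prod_{p\in S}N_{\theta(p)}. \tag{1.2}$$

For $A_1$ and $A_2$ this is the formula of [CL] and [L2]. To my knowledge it is new for all other types. For example, take $SU(n+1)$ without sources, and let $d_k$ be the degree on $\prod_j(k_j,k_j+1)$. Then

$$\sum_k d_k\,x_1^{k_1}\cdots x_n^{k_n}=\prod_{i\le j}(1-x_ix_{i+1}\cdots x_j)^{\chi(M)}\Big/\prod_i(1-x_i).$$

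**Corollary 2.** *Suppose $M$ has positive genus, all $\gamma_j(p)$ are nonnegative integers, and $\rho>0$ has no integer coordinate. Then $d(\rho)\ge1$, so (T) is solvable.*

For (P), define $\beta_\ell\in V$ by $\langle\beta_\ell,\alpha_i^\vee\rangle=\beta_{i\ell}$. Take $M=S^2$, $\gamma(P_\ell)=-\beta_\ell$ and $\rho=2\varpi-\sum_\ell\beta_\ell$. Each $\sigma\in\Sigma$ satisfies $\sigma-\rho\in\sum_\ell w_\ell\beta_\ell+Q$ for some $w_\ell\in W$. So resonance occurs only when $(\beta_{i\ell})$ lies in a locally finite union of hyperplanes.

**Corollary 3.** *If $\rho=2\varpi-\sum\beta_\ell$ is positive and nonresonant and $d(\rho)\neq0$, then (P) is solvable for every choice of the points.*

*In particular, let $m\ge3$ and $\beta_{i\ell}\in[0,1)$, let $\rho$ be nonresonant, and suppose that each index $i$ satisfies one of the following:*

* *(a) $0<\rho_i<1-\beta_{i\ell}$ for all $\ell$;*
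* *(b) $1<\rho_i<2-\beta_{ik}-\beta_{i\ell}$ for all $k\ne\ell$, and $\rho_i<2-\beta_{i\ell}-\beta_{j\ell}$ for all $\ell$ and all $j$ with $a_{ij}<0$.*

*Then $d(\rho)$ is odd. If (a) holds for all $i$, nonresonance is automatic and $d(\rho)=1$.*

The last sentence contains the theorem of [HLW].

For $SU(3)$, put $b_i=2-\rho_i=\frac13\sum_\ell(2\beta_{i\ell}+\beta_{3-i,\ell})$. Condition (1.1) forces $b_1,b_2>1$. When one of them is below $1$, there is an exact criterion.

**Theorem 4.** *Consider (P) for $SU(3)$, with $m\ge3$, $\beta_{i\ell}\in(0,1)$ and $\min(b_1,b_2)<1$. For any choice of the points, (P) is solvable if and only if*

$$\beta_{1\ell}+\beta_{2\ell}<b_i\quad\text{and}\quad\beta_{ik}+\beta_{i\ell}<b_i\qquad(i=1,2,\ \ k\ne\ell). \tag{1.3}$$

*If zero weights are allowed, (1.3) is still sufficient and its non-strict form is necessary.*

For $\beta_{1\ell}=\beta_{2\ell}$, (1.3) is the Luo–Tian inequality. Theorem 4 has no nonresonance hypothesis. Sufficiency at noncritical parameters could also be deduced from [L2], but the critical parameters and the necessity require further arguments. We make no claim about uniqueness, nor about non-existence in general when $d(\rho)=0$.

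### 1.4 Method and credit

Unlike [CL, L1, L2], we never construct bubbling solutions. We concentrate the weights near the critical points of a Morse function, in the spirit of Witten's deformation, and the generating series factorizes. (A product formula for $SU(3)$ is obtained by localization in [HWZ].) Pohozaev identities and a combinatorial lemma then determine the local factors.

Monodromy was used to quantize Toda masses in [LWYZ, LYZ], and the $A_2$ case of the congruence in Lemma 7 appears in [L2]. That blow-up forces one component to concentrate goes back to Battaglia and Mancini. Section 7 uses the $SU(2)$ monodromy constraint of Mondello and Panov [MP], and the parabolic bundle argument behind the eigenvalue inequalities of Agnihotri–Woodward [AW] and Belkale. We prove the forms we need.

We use the standard properties of the fixed point index $\operatorname{ind}(F,O)$ of a completely continuous map whose fixed point set in the open set $O$ is compact [GD]. These are additivity, homotopy invariance, the product and commutativity properties, and reduction to a closed subspace containing the range.

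## 2. Concentration

Call $(K,H)$ an *admissible pair* if:

* $K$ is a symmetric kernel on $M$, smooth off the diagonal, and $K(z,z')+2\log|z-z'|$ is smooth in conformal charts;
* each $H_j$ is smooth and positive off $S$, and $|z|^{-2\gamma_j(p)}H_j$ is smooth and positive in a conformal chart centred at $p\in S$.

Any two admissible pairs are joined by the *segment* $((1-t)K+tK',\,H^{1-t}H'^{\,t})$.

Let $X$ be the Banach space of $f=(f_1,\dots,f_n)$ with $f_j/H_j\in L^\infty(M)$. Put

$$\mu_f=\sum_jf_j\alpha_j\,dA,\qquad [f]=\mu_f(M),\qquad u_f=\int_M K(\cdot,y)\,d\mu_f(y),\qquad \Phi_j(f)=H_je^{(u_f)_j}.$$

Here $[f]$ is a mass vector. Since $X\subset L^q$ for some $q>1$, the map $f\mapsto u_f$ is compact into $C(M;V)$. Hence $\Phi:X\to X$ is completely continuous. We study

$$f_j=\lambda_j\,\kappa\,\Phi_j(f),\qquad j=1,\dots,n, \tag{2.1}$$

where $\lambda_j>0$, and $\kappa:M\to[0,1]$ is measurable and equal to $1$ on an open set $\Omega$. Solutions are smooth in $\Omega\setminus S$.

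**Lemma 5 (Pohozaev identity).** *Let $Y$ be a smooth vector field, compactly supported in $\Omega$ and vanishing on $S$. Put $K_Y(y,y')=(Y_y+Y_{y'})K(y,y')$. Then $K_Y$ and $Y\log H_j$ are bounded, and every solution of (2.1) satisfies*

$$\sum_j|\alpha_j|^2\int(\operatorname{div}Y+Y\log H_j)f_j\,dA+\iint K_Y(y,y')\,\langle d\mu_f(y),d\mu_f(y')\rangle=0 .$$

*Proof.* Boundedness holds because $Y$ is Lipschitz and vanishes on $S$.

We have $\int\operatorname{div}(f_jY)=0$, since the flux through a circle of radius $\varepsilon$ about $p\in S$ is $O(\varepsilon^{2\theta_j(p)})$. Multiply by $|\alpha_j|^2$ and sum over $j$. The terms containing $u_f$ add up to
$$2\int\langle Yu_f,d\mu_f\rangle=2\iint Y_yK\,\langle d\mu_f(y),d\mu_f(y')\rangle .$$
This converges absolutely, because $|Y|f_j\in L^q$ for some $q>2$. Now symmetrize in $y,y'$. ∎

Let $\mathcal G$ be the compact simply connected group with Cartan subalgebra $\mathrm iV$ and simple coroots $\alpha_j$. Its Chevalley generators satisfy
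$$[v,E_j]=v_jE_j,\qquad [v,F_j]=-v_jF_j,\qquad [E_j,F_k]=\delta_{jk}\alpha_j .$$
For $v,v'\in V$, the elements $\exp(2\pi\mathrm iv)$ and $\exp(2\pi\mathrm iv')$ are conjugate if and only if $v'\in Wv+Q$. Give $\mathcal G$ a bi-invariant metric.

To a smooth $V$-valued function $v$ on a plane domain we associate the $\mathcal G$-connection $d+\omega$, where

$$\omega=\tfrac12(v_z\,dz-v_{\bar z}\,d\bar z)+\sqrt\pi\sum_je^{v_j/2}(E_j\,dz-F_j\,d\bar z).$$

In its curvature the $E_j$ and $F_j$ terms cancel. What remains is $\frac14\psi\,dz\wedge d\bar z$, where $\psi$ is defined by

$$-\Delta v=4\pi\sum_je^{v_j}\alpha_j+\psi. \tag{2.2}$$

**Lemma 6 (holonomy).** *Let $v$ satisfy (2.2) in $\overline B_r\setminus\{0\}$, with $\psi$ and $v-2\gamma\log|z|$ bounded and all $\gamma_j>-1$. Let $g_r$ be the holonomy around $\partial B_r$, and $\tau(r)=\sum_j\alpha_j\int_{B_r}e^{v_j}$. Then*

$$\operatorname{dist}\big(g_r,\exp(-2\pi\mathrm i(\gamma-\tau(r)))\big)\le C\int_{B_r}|\psi|+C\sum_j\int_{\partial B_r}e^{v_j/2}. \tag{2.3}$$

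*Moreover, $g_r$ is within distance $C\int_{B_r}|\psi|$ of the conjugacy class of $\exp(-2\pi\mathrm i\gamma)$. The constant $C$ depends only on $\mathcal G$.*

*Proof.* The integral of the first term of $\omega$ over $\partial B_r$ is
$$\tfrac{\mathrm i}2\int_{\partial B_r}\partial_rv=2\pi\mathrm i(\gamma-\tau(r))-\tfrac{\mathrm i}2\int_{B_r}\psi .$$
The holonomies of two connections $\omega,\omega'$ along a loop are at distance at most $\oint|\omega-\omega'|$. This gives (2.3).

Apply (2.3) with radius $\varepsilon\to0$. Since $\int_{\partial B_\varepsilon}e^{v_j/2}=O(\varepsilon^{1+\gamma_j})$, we get $g_\varepsilon\to\exp(-2\pi\mathrm i\gamma)$.

In a radial gauge on $B_r\setminus B_\varepsilon$, the radial derivative of the angular component of the connection is the curvature. Hence the conjugacy classes of $g_r$ and $g_\varepsilon$ are at distance at most $C\int_{B_r}|\psi|$. ∎

**Lemma 7 (concentration).** *There is $\varepsilon_0>0$, depending only on $(a_{ij})$ and a positive lower bound for the $\theta_j(p)$, with the following property.*

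*Let $f^k$ solve (2.1) with $[f^k]$ bounded. Assume that $(K^k,H^k)\to(K,H)$ within a fixed segment, that $\lambda^k_j\to\lambda_j\in[0,\infty)$, and that $\kappa^k\to\kappa$ uniformly, with $\kappa^k=1$ on $\Omega$. Then, along a subsequence,*

$$\mu_{f^k}\rightharpoonup\mu=\sum_j\lambda_j\kappa H_je^{u_j}\alpha_j\,dA+\sum_{p\in\mathcal B}\sigma(p)\delta_p,\qquad u=\int K(\cdot,y)\,d\mu(y),$$

*where $\mathcal B$ is finite and $\|\sigma(p)\|\ge\varepsilon_0$. Moreover:*

1. *If $\mathcal B=\emptyset$, then $f^k$ converges in $X$.*
2. *If $p\in\mathcal B\cap\Omega$, then $\sigma(p)\in\mathcal S(\theta(p))$.*
3. *If $p\in\mathcal B\cap\Omega$, there is $j$ with $\langle\theta(p)-\sigma(p),\alpha_j\rangle<0$, and $\lambda_j=0$ for every such $j$.*

*Proof.* Write $u^k=u_{f^k}$ and $\nu^k=\sum_jf^k_j\,dA$. Pass to weak limits $\mu$ and $\nu$. Then $u^k\to u$ in $L^1$, and
$$|u^k_j|\le C+C_0\int\log^+\frac1{\operatorname{dist}(\cdot,y)}\,d\nu^k(y),$$
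with $C_0$ depending only on $(a_{ij})$.

Fix $q>1$ with all $H_j\in L^q$. If $\nu(\{p\})<\varepsilon_0$ with $\varepsilon_0$ small, the inequalities of Jensen and Hölder bound $f^k$ in $L^{(1+q)/2}$ near $p$. This is the Brezis–Merle argument [BrM]. Then $u^k$ converges uniformly near $p$. With $\mathcal B=\{p:\nu(\{p\})\ge\varepsilon_0\}$, this proves the formula for $\mu$ and assertion 1.

Fix $p\in\mathcal B\cap\Omega$ and a chart centred at $p$. Write $\sigma,\theta,\gamma$ for the values at $p$. All limits below are taken as $k\to\infty$ and then $r\to0$. In this limit $\mu_{f^k}(B_r)\to\sigma$ and $\nu^k(B_{\sqrt r}\setminus B_r)\to0$.

Let $Y_0=|z|\partial_{|z|}$ be the dilation field. Apply Lemma 5 to $Y=\zeta(|z|/r)Y_0$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. We have the following facts.

* The functions $\operatorname{div}Y+Y\log H^k_j$ and $K^k_Y$ are bounded uniformly in $r$ and $k$.
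* They equal $2\theta_j+O(r)$ on $B_r$ and $-2+O(r)$ on $B_r\times B_r$, respectively.
* $K_Y^k$ vanishes unless one variable is in $B_{2r}$, and is $O(\sqrt r)$ if the other is outside $B_{\sqrt r}$.

In the limit, $4\langle\theta,\sigma\rangle-2|\sigma|^2=0$. That is, $|\theta-\sigma|=|\theta|$.

Next write $f_j^k\,dA=e^{v^k_j}d^2z$. Then $v^k$ satisfies the hypotheses of Lemma 6, with $\psi^k$ uniformly bounded. By averaging and Cauchy–Schwarz, there is $r_k\in[r,2r]$ with
$$\sum_j\int_{\partial B_{r_k}}e^{v_j^k/2}\le C\,\nu^k(B_{2r}\setminus B_r)^{1/2}.$$
In the limit, Lemma 6 shows that $\exp(-2\pi\mathrm i(\gamma-\sigma))$ is conjugate to $\exp(-2\pi\mathrm i\gamma)$. So $\gamma-\sigma\in W\gamma+Q$. Since $w\varpi-\varpi\in Q$ for all $w$, assertion 2 follows.

Finally, $\langle\theta-\sigma,\sigma\rangle=-|\sigma|^2/2<0$, so some $j$ has $\langle\theta-\sigma,\alpha_j\rangle<0$. The mean of $\log|z-y|$ over $|z|=r$ is $\log\max(r,|y|)$. Hence the mean of $u$ over that circle is $-2\sigma\log r+o(|\log r|)$. By Jensen's inequality,
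$$\int_{\partial B_r}H_je^{u_j}\ge r^{-1+2\langle\theta-\sigma,\alpha_j^\vee\rangle+o(1)} .$$
For any such $j$, the function $H_je^{u_j}$ is therefore not integrable near $p$. So $\lambda_j=0$. ∎

We also record an elementary fact. Since $\langle\alpha_i,\alpha_j\rangle\le0$ for $i\ne j$, we have $|\sigma|^2\le\sum\sigma_j^2|\alpha_j|^2$ on $V_+$. Also $2\langle\theta,\sigma\rangle=\sum\theta_j\sigma_j|\alpha_j|^2$. Therefore

$$\sigma\in V_+\setminus\{0\},\quad|\theta-\sigma|=|\theta|\quad\Longrightarrow\quad\sigma_j\ge\theta_j\ \text{ for some }j. \tag{2.4}$$

## 3. The generating series

In this section $\kappa=1$ and $\Omega=M$. For solutions of (2.1) with bounded mass, Lemma 7 gives two facts, uniformly along segments of admissible pairs.

* If all $\lambda_j$ range over a compact subset of $(0,\infty)$, the solutions form a relatively compact set.
* If all $\lambda_j\to0$, then $\operatorname{dist}([f],\Sigma)\to0$.

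For $\sigma\in V_+$ let $O_\sigma=\{f:\|[f]-\sigma\|<\eta\}$, where $\eta$ is so small that no point of $\Sigma\setminus\{\sigma\}$ is within $2\eta$ of $\sigma$. By the two facts,
$$c_\sigma=\operatorname{ind}(\lambda\Phi,O_\sigma)$$
is defined for small scalar $\lambda>0$. It is independent of $\lambda$, of $\eta$ and of the admissible pair, and it vanishes for $\sigma\notin\Sigma$. In $O_0$ we can deform $\lambda$ all the way to $0$, by Lemma 7(1). So $c_0=1$.

We call $\mathcal Z=\sum c_\sigma x^\sigma$ the series of the surface with its sources.

Put $I_j(f)=\int\Phi_j(f)\,dA$, and for $s\ge0$ let
$$F^s_j=\frac{\rho_j\Phi_j}{s+I_j}.$$
For $K=4\pi G$, the fixed points of $F^0$ correspond to the solutions $u=u_f$ of (T). By commutativity of the index, $d(\rho)=\operatorname{ind}(F^0,X)$.

**Proposition 8.** *For nonresonant $\rho$ and any admissible pair, $F^0$ has a compact fixed point set, and $\operatorname{ind}(F^0,X)=\sum_{\sigma<\rho}c_\sigma$.*

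*Proof.* A fixed point of $F^s$ solves (2.1) with
$$\lambda_j=\frac{\rho_j}{s+I_j},\qquad [f]_j=\rho_j-s\lambda_j .$$
The norm $\|u_f\|_{L^1}$ is bounded, so Jensen's inequality bounds $I_j$ from below. Hence $\lambda_j$ is bounded above.

Take a sequence of fixed points with $s$ bounded, and suppose $\mathcal B\neq\emptyset$. Then $\sigma=\sum_p\sigma(p)$ lies in $\Sigma$, and $\sigma\le\rho$. By Lemma 7(3) some $\lambda_j^k\to0$, and then $\sigma_j=\lim[f^k]_j=\rho_j$. This contradicts nonresonance. So the fixed points are compact for $s$ in bounded intervals, and $\operatorname{ind}(F^s,X)$ does not depend on $s$.

Take $\eta$ so small that $\sigma_j+\eta<\rho_j$ for all $j$ and all $\sigma\in\Sigma$ with $\sigma<\rho$. Since $\lambda_j\le\rho_j/s$, for large $s$ all fixed points of $F^s$ lie in the corresponding disjoint sets $O_\sigma$.

On each of these sets use the homotopy $(1-t)F^s+ts^{-1}\Phi$. Its fixed points solve (2.1) with
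$$\lambda_j=\frac{(1-t)\rho_j}{s+I_j}+\frac ts=O(1/s).$$
So for large $s$ none of them lies on $\partial O_\sigma$.

Fix such an $s$. If $\lambda_j\to0$ along a sequence of these fixed points, then $t\to0$ and $I_j\to\infty$. Hence $\liminf[f]_j=\liminf\lambda_jI_j\ge\rho_j$, which is impossible in $O_\sigma$. So the $\lambda_j$ are bounded below, and the homotopy has a compact fixed point set. Therefore $\operatorname{ind}(F^s,O_\sigma)=c_\sigma$. ∎

To prove Theorem 1 it remains to show that $\mathcal Z$ equals (1.2).

## 4. Localization

Fix $L>0$, and write $\equiv$ for equality of all coefficients with $\|\sigma\|<L$.

Fix a finite set $\Theta$ of vectors $\theta$ with all $\theta_j>0$, containing $\varpi$ and all the $\theta(p)$. Let $\widehat\Sigma$ be the locally finite additive semigroup generated by the sets $\mathcal S(\theta)$, $\theta\in\Theta$. Take $\varepsilon_0$ valid for all of $\Theta$. Fix $0<\eta<\min(1,\varepsilon_0/3)$ such that distinct elements of $\widehat\Sigma$ of norm at most $L+2$ are more than $3\eta$ apart.

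**Local models.** Put $q_\pm=\pm|z|^2$ and $q_0=\operatorname{Re}z^2$. For $\theta\in\Theta$, $*\in\{+,-,0\}$ and $\Lambda>0$, let $\Phi^*_\theta$ be the map defined like $\Phi$, but on the unit disc and with

$$K=-2\log|z-z'|,\qquad H_j\,dA=|z|^{2\theta_j-2}e^{\Lambda q_*}\,d^2z .$$

Let $\operatorname{out}(f)=\sum_j\int_{|z|>1/2}|f_j|\,dA$ and
$$O'_\sigma=\{f:\ \|[f]-\sigma\|<\eta,\ \operatorname{out}(f)<\eta\}.$$
For small $\lambda>0$ set

$$\mathcal Z^*_\theta=\sum_{\sigma\in\widehat\Sigma,\ \|\sigma\|<L}\operatorname{ind}(\lambda\Phi_\theta^*,O'_\sigma)\,x^\sigma .$$

This polynomial may depend on $\Lambda$, but it does not involve any surface.

**Adapted Morse functions.** Call a Morse function $\varphi$ on $M$ *adapted* if its critical set $\mathrm{Cr}$ contains $S$, and $\varphi=\varphi(p)+q_{*(p)}(z)$ in disjoint conformal charts $\{|z|<2\}$ centred at the points $p\in\mathrm{Cr}$.

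By the Morse lemma and the disc theorem, any Morse function with at least $|S|$ critical points becomes adapted after composition with a diffeomorphism and multiplication by a positive constant. We may prescribe which critical points go to the points of $S$.

**Proposition 9.** *Let $\varphi$ be adapted. For all sufficiently large $\Lambda$, the factors below are defined, are independent of small $\lambda$, and have constant term $1$, and*

$$\mathcal Z\equiv\prod_{p\in\mathrm{Cr}}\mathcal Z^{*(p)}_{\theta(p)} .$$

*Every exponent $\sigma$ occurring in a factor $\mathcal Z_\theta^\pm$ satisfies $\pm(|\theta-\sigma|-|\theta|)\ge0$.*

*Proof.* Let $D_p=\{|z|<1\}$ in the chart at $p$. Choose an admissible pair $(K,H^0)$ such that:

* $K=-2\log|z-z'|$ on each $D_p\times D_p$, and $K=0$ on $D_p\times D_{p'}$ for $p\ne p'$;
* $H^0_j\,dA=|z|^{2\gamma_j(p)}d^2z$ on each $D_p$.

Such a $K$ is obtained by adding a smooth symmetric function to $4\pi G$. We compute $\mathcal Z$ using $K$ and $H_j=H_j^0e^{\Lambda\varphi}$.

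*Step 1: confinement.* Let $\Omega$ be a union of some of the discs $D_p$, and let $r\Omega$ be the union of the concentric discs of radius $r$. Let $\kappa_t$ equal $1$ on $\Omega$ and $t\in[0,1]$ elsewhere. Put $\operatorname{out}(f)=\sum_j\int_{M\setminus\frac12\Omega}|f_j|\,dA$, and define $O'_\sigma$ as before. Consider the solutions of

$$f=\lambda\kappa_t\Phi(f),\qquad\|[f]\|\le L+1,\qquad\operatorname{out}(f)\le\eta. \tag{4.1}$$

Take a cutoff $\zeta\ge0$, compactly supported in $\Omega$ and equal to $1$ on $\frac34\Omega$. Lemma 5 with $Y=\zeta\nabla\varphi$ gives

$$\Lambda\sum_j|\alpha_j|^2\int\zeta|\nabla\varphi|^2f_j\,dA\le C, \tag{4.2}$$

with $C$ independent of $\Lambda,\lambda,t$.

Fix $\Lambda$ large. Then the mass in $\frac34\Omega\setminus\frac14\Omega$ is less than $\eta$. So the mass outside $\frac14\Omega$ is less than $2\eta<\varepsilon_0$. For any sequence of solutions of (4.1) with $\lambda$ bounded, $\mathcal B$ therefore lies in the closure of $\frac14\Omega$. Lemma 7 now gives, uniformly in $t$:

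* (i) the solutions of (4.1) form a compact set when $\lambda$ ranges over a compact subset of $(0,\infty)$;
* (ii) as $\lambda\to0$, we have $\operatorname{out}(f)\to0$ and $\operatorname{dist}([f],\widehat\Sigma)\to0$.

Hence, for $\sigma\in\widehat\Sigma$ with $\|\sigma\|<L$, the index $\operatorname{ind}(\lambda\kappa_t\Phi,O'_\sigma)$ is defined for small $\lambda$ and is independent of $\lambda$ and $t$. For $\sigma=0$ it equals $1$, as in Section 3.

Take $\Omega=D_p$ and $t=0$. The map then reduces to $\lambda e^{\Lambda\varphi(p)}\Phi^{*(p)}_{\theta(p)}$. This proves that the local factors are well defined and have constant term $1$.

*Step 2: factorization.* Now let $\Omega$ be the union of all the discs. For $t=1$, estimate (4.2) also holds with $\zeta=1$, and without the assumption on $\operatorname{out}(f)$. So for large $\Lambda$, every fixed point of $\lambda\Phi$ in $O_\sigma$ lies in $O'_\sigma$. Thus
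$$c_\sigma=\operatorname{ind}(\lambda\kappa_1\Phi,O'_\sigma)=\operatorname{ind}(\lambda\kappa_0\Phi,O'_\sigma).$$

The last map takes values in the subspace of densities supported in $\Omega$. On that subspace it is the product of the local maps, by the choice of $K$.

By (ii), for small $\lambda$ every local solution of (4.1) has $\operatorname{out}<\eta/|\mathrm{Cr}|$, and has mass within $\eta/|\mathrm{Cr}|$ of $\widehat\Sigma$. So the fixed points in $O'_\sigma$ are exactly those in the disjoint sets $\prod_pO'_{\tau(p)}$, where $\tau(p)\in\widehat\Sigma$ and $\sum_p\tau(p)=\sigma$. Additivity and the product property give the factorization.

*Step 3: supports.* Suppose $x^\sigma$ occurs in $\mathcal Z^\pm_\theta$. Then there are local fixed points with $\lambda\to0$, $[f]\to\sigma$ and $\operatorname{out}(f)\to0$. Lemma 5 with $Y=\zeta Y_0$ gives
$$4\langle\theta,\sigma\rangle-2|\sigma|^2\pm2\Lambda\sum_j|\alpha_j|^2\int|z|^2f_j\,dA=o(1).$$
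Hence $\pm(|\sigma|^2-2\langle\theta,\sigma\rangle)\ge0$. ∎

## 5. Proof of Theorem 1

**Lemma 10.** *If $|\theta-\rho|>|\theta|$, then $\displaystyle\sum_{w:\ \theta-w\theta<\rho}\det w=0$.*

*Proof.* Put $\xi=\theta-\rho$ and write $w\theta-\xi=\sum_jt_j(w)\alpha_j$. The sum in question is
$$\sum_{w}\det w\prod_j\mathbf 1_{\{t_j(w)>0\}} .$$

Replacing $w$ by $s_jw$ reverses $\det w$ and changes only the coordinate $t_j$. So the alternating sum of any function of the other coordinates vanishes. We may therefore replace any factor $\mathbf 1_{\{t_j>0\}}$ by $\mathbf 1_{\{t_j>0\}}-1=-\mathbf 1_{\{t_j\le0\}}$.

Do this successively for all $j$ with $\langle\xi,\alpha_j\rangle<0$. A nonzero term then has $t_j\langle\xi,\alpha_j\rangle\ge0$ for all $j$. This gives $\langle w\theta-\xi,\xi\rangle\ge0$, hence $|\xi|\le|\theta|$. So there is no nonzero term. ∎

Fix $L$. Let $\theta'=(2L+1)\varpi$ and $\Theta=\{\varpi,\theta'\}\cup\{\theta(p):p\in S\}$. We apply Proposition 9 to finitely many surfaces and Morse functions, and we fix one $\Lambda$ large enough for all of them.

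**Step 1: comparing Morse functions.** The sphere without sources has Morse functions whose numbers of (minima, saddles, maxima) are $(1,0,1)$, $(2,1,1)$ and $(1,1,2)$. All three compute the same series, so
$$\mathcal Z^+_\varpi\mathcal Z^0_\varpi\equiv1\equiv\mathcal Z^-_\varpi\mathcal Z^0_\varpi .$$
In particular $\mathcal Z^+_\varpi\equiv\mathcal Z^-_\varpi$.

On the sphere with one source $\theta\in\Theta$, use an adapted $\varphi$ with two critical points, and also $-\varphi$. This gives $\mathcal Z^+_\theta\mathcal Z^-_\varpi\equiv\mathcal Z^-_\theta\mathcal Z^+_\varpi$. Hence $\mathcal Z^+_\theta=\mathcal Z^-_\theta$, and we call this polynomial $\mathcal Z_\theta$. By the last assertion of Proposition 9,

$$\text{every exponent $\sigma$ of $\mathcal Z_\theta$ satisfies }|\theta-\sigma|=|\theta|. \tag{5.1}$$

By (2.4), it follows that $\mathcal Z_{\theta'}=1$.

On $M$, take an adapted Morse function with local maxima at the points of $S$. The number of extrema minus the number of saddles is $\chi(M)$, so

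$$\mathcal Z\equiv\mathcal Z_\varpi^{\,\chi(M)-|S|}\prod_{p\in S}\mathcal Z_{\theta(p)}. \tag{5.2}$$

**Step 2: an obstruction.** Fix $\theta\in\Theta$. Consider $S^2=\mathbb C\cup\{\infty\}$ with $\theta(0)=\theta$ and $\theta(\infty)=\theta'$. Its series is $\equiv\mathcal Z_\theta\mathcal Z_{\theta'}=\mathcal Z_\theta$. Use the admissible pair

$$K=-\log\frac{|z-z'|^2}{(1+|z|^2)(1+|z'|^2)},\qquad H_j\,dA=\frac{|z|^{2\theta_j-2}\,d^2z}{(1+|z|^2)^{\theta_j+\theta'_j}}. \tag{5.3}$$

Take $Y=Y_0$ and put $a(z)=|z|^2/(1+|z|^2)$. Then
$$K_Y=-2+2a(z)+2a(z'),\qquad \operatorname{div}Y+Y\log H_j=2\theta_j-2(\theta_j+\theta_j')a .$$
For a fixed point $f$ of $F^0$, Lemma 5 becomes
$$|\theta|^2-|\theta-\rho|^2=2\Big\langle\theta+\theta'-\rho,\int a\,d\mu_f\Big\rangle .$$

If $\|\rho\|<L$, the right side is positive, because $\langle\rho,\alpha_j^\vee\rangle\le2\rho_j<\theta'_j$. So there is no fixed point when $\|\rho\|<L$ and $|\theta-\rho|>|\theta|$. By Proposition 8, for every such nonresonant $\rho$, the coefficients of $\mathcal Z_\theta$ with exponent $<\rho$ sum to zero. By Lemma 10, the same is true of $N_\theta$.

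**Step 3: $\mathcal Z_\theta\equiv N_\theta$.** Suppose not. Let $\sigma$ be an exponent of minimal norm occurring in $\mathcal Z_\theta-N_\theta$, so that $\|\sigma\|<L$. Both constant terms are $1$, so $\sigma\ne0$. By (5.1) and the definition of $N_\theta$, we have $|\theta-\sigma|=|\theta|$. Thus $\langle\theta-\sigma,\sigma\rangle<0$, and some $j$ has $\langle\theta-\sigma,\alpha_j\rangle<0$.

Put $\rho=\sigma+\varepsilon\alpha_j+\varepsilon^2\sum_i\alpha_i$. For small $\varepsilon>0$ we have $\|\rho\|<L$ and $|\theta-\rho|>|\theta|$. Also, every $\tau\in\widehat\Sigma$ with $\tau\le\rho$ satisfies $\tau\le\sigma<\rho$. In particular $\rho$ is nonresonant.

By Step 2, the coefficients of $\mathcal Z_\theta-N_\theta$ with exponent $\le\sigma$ sum to zero. By minimality, exactly one of them is nonzero. This is a contradiction.

Since $L$ was arbitrary, (5.2) shows that $\mathcal Z$ equals (1.2). Proposition 8 completes the proof of Theorem 1. ∎

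## 6. Proofs of the corollaries

**Corollary 2.** Here $\Sigma\subset Q$, so $\rho$ is nonresonant. By Weyl's denominator formula, $N_\varpi=\prod_{\alpha>0}(1-x^\alpha)$. By his character formula, $N_{\varpi+\gamma}/N_\varpi=\sum_\xi x^{\gamma-\xi}$. The sum runs over the weights, with multiplicity, of the irreducible representation of highest weight $\gamma$. Since $\chi(M)\le0$, the series (1.2) has nonnegative coefficients and constant term $1$. ∎

**Corollary 3.** On the round sphere take $K$ as in (5.3) and

$$H_j=\exp\sum_\ell\beta_{j\ell}K(\cdot,P_\ell). \tag{6.1}$$

If $d(\rho)\ne0$, then $F^0$ has a fixed point $f$. Write $f_j\,dA=e^{v_j}d^2z$. Because $\rho=2\varpi-\sum\beta_\ell$, the multiples of $\log(1+|z|^2)$ in $v$ cancel. So $v$ satisfies (2.2) with $\psi=0$ away from the $P_\ell$. Also $v+2\beta_\ell\log|z-P_\ell|$ is continuous at $P_\ell$, and $v=-4\varpi\log|z|+O(1)$ at infinity. These properties say exactly that $U_j=\frac12(v_j+\log2\pi)$ solves (P).

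If (a) holds for all $i$, then by (2.4) the only $\sigma\in\Sigma$ with $\sigma\le\rho$ is $0$. So $\rho$ is nonresonant and $d(\rho)=1$.

In general, let $J$ be the set of indices satisfying (b). Call a set $I$ of indices *independent* if no two of them are adjacent in the Dynkin diagram. If $w=\prod_{i\in I}s_i$ with $I$ independent, then $\theta-w\theta=\sum_{i\in I}\theta_i\alpha_i$.

For any other $w$, apply a reduced word to $\theta$ letter by letter. Each letter $s_i$ adds a positive multiple of $\alpha_i$ to $\theta-w\theta$. At the first letter $i$ adjacent to an earlier letter $j$, this multiple is at least $\theta_i+\theta_j>\rho_i$. So such $w$ do not contribute to $d(\rho)$.

Expand (1.2), using the binomial series for $N_\varpi^{2-m}$. By (a) and (b), a product of terms indexed by independent sets has exponent $<\rho$ exactly when these sets are disjoint and contained in $J$. Hence $d(\rho)$ is the sum of the coefficients of $\Pi^{2-m}\Pi^m=\Pi^2$ in the ring $\mathbb Z[X_i:i\in J]/(X_i^2)$, where
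$$\Pi=\sum_{I\subset J\text{ independent}}(-1)^{|I|}\prod_{i\in I}X_i .$$
In this ring $\Pi^2=1$ modulo $2$, so $d(\rho)$ is odd. ∎

## 7. Proof of Theorem 4

For a solution of (P), of any type, put $v_j=2U_j-\log2\pi$. The connection $d+\omega$ is then flat on $\mathbb C\setminus\{P_\ell\}$. By Lemma 6, its holonomy around $P_\ell$ is conjugate to $\exp(2\pi\mathrm i\beta_\ell)$.

As $r\to\infty$, we have $\int_{\partial B_r}e^{v_j/2}\to0$ and $\int_{\partial B_r}\partial_rv\to-8\pi\varpi$. As in Lemma 6, the holonomy around $\partial B_r$ tends to $\exp(4\pi\mathrm i\varpi)=1$. By flatness, the holonomy at infinity is trivial.

### 7.1 Sufficiency

Assume (1.3), with $\beta_{i\ell}\in[0,1)$. By symmetry we may assume $b_2<1$. Since $b_1\le2b_2$, we have $\rho_1>0$ and $\rho_2>1$. All $\theta_i(p)$ lie in $(0,1]$. Condition (1.3) gives

$$\rho_i<\theta_1(p)+\theta_2(p),\qquad\rho_i<\theta_i(p)+\theta_i(p')\qquad(i=1,2;\ \ p\ne p'\in S^2). \tag{7.1}$$

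**Local masses.** We claim that $\mathcal S(\theta)=\theta-W\theta$ when $0<\theta_1,\theta_2\le1$. Write $\theta-\sigma=w(\theta-\xi)$ with $\xi=k\alpha_1+l\alpha_2\in Q$. Then
$$k^2-kl+l^2=k\theta_1+l\theta_2 .$$
This forces $k,l\ge0$ and $(k-l)^2+(k-1)^2+(l-1)^2\le2$. There are three possibilities:

* $\xi=0$;
* $\xi$ is a root, and then $\theta-\xi$ is the reflection of $\theta$ in that root;
* $(k,l)\in\{(2,1),(1,2),(2,2)\}$, and then $\theta=\varpi$.

In each case $\theta-\xi\in W\theta$, which proves the claim.

The nonzero elements of $\theta-W\theta$ are $\theta_1\alpha_1$, $\theta_2\alpha_2$, and three vectors having a coordinate equal to $\theta_1+\theta_2$.

**The degree near $\rho$.** Let $\rho'$ be nonresonant and so close to $\rho$ that it satisfies (7.1) and $\rho_2'>1$. Only the terms $1-x^{\theta_1\alpha_1}-x^{\theta_2\alpha_2}$ of each $N_\theta$ contribute to $d(\rho')$. In a contributing product, each simple root occurs at most once.

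Represent $x^{\theta_2\alpha_2}$ by $T$ in every factor. Represent $x^{\theta_1\alpha_1}$ by $X_\ell$ at $P_\ell$, and by $X_0$ in $N_\varpi$. Impose $T^2=0$ and $X_kX_\ell=0$ for all $k,\ell$, and set $X_\ell=0$ if the corresponding $\theta_1$ exceeds $\rho_1'$. Then $d(\rho')$ is the sum of the coefficients of

$$(1-X_0-T)^{2-m}\prod_{\ell=1}^m(1-X_\ell-T)=1-2T-\Big((2-m)X_0+\sum_{\ell=1}^m X_\ell\Big)(1-T).$$

So $d(\rho')=-1$.

**Passing to the limit.** Keep the weights (6.1). Take nonresonant $\rho^k\to\rho$ and corresponding fixed points $f^k$. The $\lambda_j^k$ are bounded, as in Proposition 8, so Lemma 7 applies. If $\mathcal B=\emptyset$, the limit gives a solution of (P), as in Section 6.

Suppose $\mathcal B\ne\emptyset$. By (7.1), each atom is $\theta_1(p)\alpha_1$ or $\theta_2(p)\alpha_2$, and each kind occurs at most once. By Lemma 7(3), an atom of kind $j$ forces $\lambda_j=0$, and hence $\rho_j=\theta_j(p)\le1$. Since $\rho_2>1$, there is exactly one atom. It equals $\theta_1(p)\alpha_1=\rho_1\alpha_1$, and $\lambda_1=0<\lambda_2$.

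The limit density $f_2$ has mass $\rho_2$ and satisfies
$$f_2=\lambda_2H_2\exp\Big(-\theta_1(p)K(\cdot,p)+2\int K(\cdot,y)f_2(y)\,dA\Big).$$
The last integral is continuous, by the Brezis–Merle argument. So $f_2$ solves the rank one problem with source strengths
$$\gamma_*=\theta_1(p)+\theta_2(p)-1\ \text{ at }p,\qquad -\beta_{2\ell}\ \text{ at the }P_\ell\ne p .$$
By (7.1) we have $0<\gamma_*\le1$. The relation $2\rho_2-\rho_1=2-\sum_\ell\beta_{2\ell}$ becomes
$$2\rho_2=2+\gamma_*-\sum_{P_\ell\ne p}\beta_{2\ell}.$$

Rotate the sphere so that $\infty$ is not a source. By the last relation and Section 6, $f_2$ gives a solution of (P) of type $A_1$. Its holonomies are matrices in $SU(2)$ with product $1$ and with eigenvalues $e^{\pm\mathrm i\pi\gamma_*}$ and $e^{\pm\mathrm i\pi\beta_{2\ell}}$.

In the unit sphere $S^3=SU(2)$, their distances from $1$ are $\pi\gamma_*$ and $\pi\beta_{2\ell}$. The triangle inequality gives $\gamma_*\le\sum_{P_\ell\ne p}\beta_{2\ell}$. Thus $\rho_2\le1$, a contradiction. This proves sufficiency.

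### 7.2 Necessity

Suppose (P) has a solution. Use the standard representation of $SU(3)$, with basis $\mathbf e_1,\mathbf e_2,\mathbf e_3$ and upper triangular $E_1,E_2$. Write
$$v=\operatorname{diag}(v^1,v^2,v^3),\qquad -\beta_\ell=\operatorname{diag}(t^1_\ell,t^2_\ell,t^3_\ell).$$
Then
$$t_\ell^2-t_\ell^1=\beta_{1\ell},\qquad t^3_\ell-t^2_\ell=\beta_{2\ell},\qquad\sum_at^a_\ell=0,\qquad\sum_\ell t^1_\ell=-b_1 .$$

The section $\phi=e^{v^3/2}\mathbf e_3$ is holomorphic for $d+\omega$. In a parallel unitary frame it is a multivalued holomorphic map to $\mathbb C^3$ with monodromy in $SU(3)$. Its monodromy at $P_\ell$ is conjugate to the inverse of the holonomy, so it has eigenvalues $e^{2\pi\mathrm it^a_\ell}$. Its monodromy at infinity is trivial.

The form of $\omega$ shows that $\phi,\phi',\phi''$ are linearly independent and that $|\phi\wedge\phi'|=\sqrt\pi\,e^{(v^2+v^3)/2}$. Hence $|\phi|\asymp|z|^2$ at infinity, and near $P_\ell$

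$$|\phi|\asymp|z-P_\ell|^{t_\ell^3},\qquad|\phi\wedge\phi'|\asymp|z-P_\ell|^{t^2_\ell+t^3_\ell}. \tag{7.2}$$

Extend the flat bundle to a holomorphic bundle on $S^2$. At infinity use the flat extension. Near $P_\ell$, in an orthonormal eigenbasis of the monodromy, declare the sections to be
$$\big((z-P_\ell)^{t^a_\ell}g_a(z)\big)_{a=1,2,3},\qquad g_a\text{ holomorphic}.$$
The determinant of this bundle is trivial. By Riemann–Roch it has at least three independent sections. So there is a nonzero section $s$ satisfying any two linear conditions. We use two choices.

* **(I)** $g_1=0$ at two points $P_k,P_{k'}$. Put $e_\ell=t^2_\ell$ for $\ell=k,k'$.
* **(II)** $g_1=g_2=0$ at one point $P_k$. Put $e_k=\min(t^1_k+1,t^3_k)$.

At all other points put $e_\ell=t^1_\ell$. In both cases $|s|=O(|z-P_\ell|^{e_\ell})$ near each $P_\ell$.

Let $\xi=s\prod_\ell(z-P_\ell)^{-e_\ell}$. Then $|\xi|^2$ is single-valued, extends subharmonically to $\mathbb C$, and is $O(|z|^{-2\sum e_\ell})$ at infinity. Since $\xi\not\equiv0$, the maximum principle gives $\sum e_\ell\le0$. In the two cases this reads

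$$\beta_{1k}+\beta_{1k'}\le b_1,\qquad\min(1,\beta_{1k}+\beta_{2k})\le b_1 .$$

The same inequalities hold with the indices $1$ and $2$ exchanged. Since $\min(b_1,b_2)<1$, it follows that $\beta_{1k}+\beta_{2k}<1$ for every $k$. This proves the non-strict form of (1.3).

Now let all $\beta_{i\ell}>0$, so that $t^1_\ell<t^2_\ell<t^3_\ell<t^1_\ell+1$. Suppose that equality holds somewhere in (1.3). By symmetry we may assume that $\sum e_\ell=0$ in (I) or (II).

Then $|\xi|^2$ is bounded and subharmonic on $\mathbb C$, hence constant. Since $\Delta|\xi|^2=4|\xi'|^2$, the vector $\xi$ is constant. It is a common eigenvector of the monodromy, with eigenvalue $e^{2\pi\mathrm ie_\ell}$ at $P_\ell$. Therefore
$$R=\langle\phi,\xi\rangle\prod_\ell(z-P_\ell)^{-e_\ell}$$
is single-valued and holomorphic.

By (7.2) and the growth of $\phi$, the function $R$ is a polynomial of degree at most $2$, and it vanishes at $P_\ell$ whenever $e_\ell<t_\ell^3$. It is nonzero because $\phi,\phi',\phi''$ are independent.

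In case (I), $R$ vanishes at all $m\ge3$ points, which is impossible.

In case (II), take $\ell\ne k$ and write $\phi_a=(z-P_\ell)^{t^a_\ell}g_a$. By (7.2), the $g_a$ are holomorphic, with $g_1(P_\ell)=g_2(P_\ell)=0$ and $g_3(P_\ell)\neq0$. If $g_1'(P_\ell)\ne0$, then
$$|\phi_1\phi_3'-\phi_3\phi_1'|\asymp|z-P_\ell|^{t_\ell^1+t^3_\ell},$$
which contradicts (7.2) because $t^1_\ell<t^2_\ell$. So $g_1$ vanishes to order at least two.

The eigenvalues at $P_\ell$ are distinct, so $\xi$ is a multiple of the first eigenvector. Thus $R$ is $g_1$ times a nonvanishing holomorphic function near $P_\ell$. Hence $R$ has at least $2(m-1)\ge4$ zeros counted with multiplicity, which is again impossible.

So all inequalities in (1.3) are strict. ∎

## References

[AW] S. Agnihotri, C. Woodward, *Eigenvalues of products of unitary matrices and quantum Schubert calculus*, Math. Res. Lett. 5 (1998).

[BJMR] L. Battaglia, A. Jevnikar, A. Malchiodi, D. Ruiz, *A general existence result for the Toda system on compact surfaces*, arXiv:1306.5404.

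[BM] L. Battaglia, A. Malchiodi, *Existence and non-existence results for the SU(3) singular Toda system on compact surfaces*, arXiv:1508.00929.

[BrM] H. Brezis, F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. PDE 16 (1991).

[CL] C.-C. Chen, C.-S. Lin, *Topological degree for a mean field equation on Riemann surfaces*, Comm. Pure Appl. Math. 56 (2003); *Mean field equation of Liouville type with singular data: topological degree*, ibid. 68 (2015).

[GD] A. Granas, J. Dugundji, *Fixed Point Theory*, Springer, 2003.

[HLW] A. Hyder, C.-S. Lin, J. Wei, *On SU(3) Toda system with multiple singular sources*, arXiv:1902.07298.

[HWY] A. Hyder, J. Wei, W. Yang, *On the general Toda system with multiple singular points*, arXiv:1904.05549.

[HWZ] Z. Hu, H. Wang, L. Zhang, *Degree formulas for singular Toda systems of Keller–Segel type on Riemann surfaces with boundary*, arXiv:2612.00743.

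[L1] Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, *The topological degree of the regular SU(3) Toda system*, arXiv:2611.20013.

[L2] Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, *Degree counting for singular SU(3) Toda systems*, arXiv:2611.40595.

[LT] F. Luo, G. Tian, *Liouville equation and spherical convex polytopes*, Proc. Amer. Math. Soc. 116 (1992).

[LWYZ] C.-S. Lin, J. Wei, W. Yang, L. Zhang, *On rank-2 Toda systems with arbitrary singularities: local mass and new estimates*, Anal. PDE 11 (2018).

[LYZ] C.-S. Lin, W. Yang, X. Zhong, *A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$*, J. Differential Geom. 114 (2020).

[MP] G. Mondello, D. Panov, *Spherical metrics with conical singularities on a 2-sphere: angle constraints*, Int. Math. Res. Not. (2016).

[N] Z. Nie, *Analysis of blowup masses in constant-coefficient Toda systems: W-invariants and Weyl orbits*, arXiv:2610.38905.
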